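\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cay}{\mathcal{C}}
\numberwithin{equation}{section}

\title[Vertex-transitive graphs of polynomial growth: a short proof]{A short proof of the finitary structure theorem for vertex-transitive graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Tessera and Tointon's finitary form of Trofimov's theorem on vertex-transitive graphs of polynomial growth. The original proof rests on the Breuillard--Green--Tao theorem on finite approximate groups and on Carolino's extension of it to locally compact groups. Ours uses neither, and needs no topological groups, Lie groups or ultraproducts. We take a function attaining the $\ell^2\to\ell^4$ norm of the operator that averages over balls and, following a scheme recently announced by Jing and Tran, use it to linearise the automorphism group near the identity. A short-basis argument then produces the nilpotent subgroup. All of the bounds are effective.
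\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the extent to which the volumes of balls in a vertex-transitive graph determine its structure. For a connected, locally finite vertex-transitive graph $\Gamma$, let $\beta_\Gamma(n)$ be the number of vertices within distance $n$ of a given one. One says that $\Gamma$ has \emph{polynomial growth} if $\beta_\Gamma$ is bounded above by a polynomial. Gromov \cite{gromov} proved that a group with a Cayley graph of polynomial growth is virtually nilpotent. Trofimov \cite{trof} proved that any vertex-transitive graph of polynomial growth is quasi-isometric to a locally finite Cayley graph of such a group; see also Woess \cite{woess}.

Breuillard, Green and Tao \cite{bgt} showed that for Cayley graphs it is enough to control the growth at one large scale, and Tessera and Tointon \cite{tt} did the same for vertex-transitive graphs. To state the latter result, call a map between metric spaces a \emph{$(1,\Delta)$-quasi-isometry} if it alters each distance by at most $\Delta$ and every point of the target is within $\Delta$ of its image.

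\begin{theorem}[main result, simple form; Tessera--Tointon {\cite[Theorem 1.3]{tt}}]\label{thm:simple}
Let $K\ge1$, and let $n\in\N$ be sufficiently large in terms of $K$. If a connected, locally finite vertex-transitive graph $\Gamma$ satisfies $\beta_\Gamma(3n)\le K\beta_\Gamma(n)$, then it admits a $(1,O_K(n))$-quasi-isometry to a locally finite Cayley graph of a group with a nilpotent normal subgroup whose rank, step and index are all $O_K(1)$.
\end{theorem}

Our purpose is to prove this, in the full form stated below as Theorem \ref{thm:main}, from first principles.

The only proof we know of is the original one. It regards $\Aut(\Gamma)$ as a locally compact group with a Haar measure, and then applies three substantial results in turn. Carolino's theorem on locally compact approximate groups \cite{carolino} gives a discrete quotient. The Breuillard--Green--Tao theorem \cite{bgt} makes this quotient virtually nilpotent, modulo a finite subgroup. Finally, a result from Tointon's work on nilpotent approximate groups \cite{tointon} bounds the vertex stabilisers. The first two of these rely on the solution of Hilbert's fifth problem, and their proofs are ineffective.

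We use none of these results, nor Gromov's theorem. The most advanced tool we need is the spectral theorem for compact self-adjoint operators. The proof has three steps.
\begin{enumerate}[label=(\arabic*)]
\item Let $T$ be the operator that averages a function over balls of radius $n$. Some function $v$ maximises $\|Tv\|_4/\|v\|_2$, and it is concentrated in a ball of radius $O_K(n)$.
\item The Euler--Lagrange equation of $v$ yields a projection $P$ of bounded rank such that $\|(g-1)P\|\ll_K\|P(g-1)P\|$ for every automorphism $g$. The matrices $P(g-1)P$ therefore behave like logarithms of the automorphisms near the identity.
\item These automorphisms generate a subgroup of bounded index. Choosing generators for it greedily, smallest first, shows that it is nilpotent of bounded rank and step modulo a subgroup with small orbits.
\end{enumerate}

The closest earlier work is the recent announcement of Jing and Tran \cite{jt}, which sketches a quantitative structure theory for approximate groups with a bi-invariant measure. \emph{The scheme of step (2) is theirs.} They choose a vector that is a multiple of a weighted average of translates of a fixed function, form a spectral projection $P$ from the same weights, and use the matrices $P(g-1)P$ to obtain a metric of the kind introduced in work on Hilbert's fifth problem by Gleason \cite{gleason}. Proposition \ref{prop:P} below is a version of their `weighted Peter--Weyl theorem'. They prepare for this with constructions of Sanders, Massicot--Wagner and Croot--Sisask and with specially designed weights, and they go on to build a Lie model. They announce quasipolynomial bounds in the Breuillard--Green--Tao theorem, which are much better than our bounds. They also report that Gupta \cite{gupta} has obtained such bounds by a different method; we have not seen that paper.

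Our contribution is to observe that an $\ell^2\to\ell^4$ extremiser makes all of this preparation unnecessary. It lives on the graph itself, so no invariant measure on the group is needed, and it gives the key inequality for all $g$ in a few lines. We also avoid the Lie model, by using the short bases from Gromov's work on almost flat manifolds \cite{almost.flat,bk}. The shrinking of commutators that underlies that device is classical, and is also central to \cite{bgt}. Other borrowed arguments are credited where they appear, and all are proved in full.

\subsection*{Notation}
Both $X=O_K(Y)$ and $X\ll_KY$ mean that $X$ is at most $Y$ times a constant depending only on $K$, and similarly for other subscripts. We write $H<G$ for a subgroup, not necessarily proper, and $[g,h]=g^{-1}h^{-1}gh$. The \emph{rank} of a group is the least size of a generating set.

\section{Detailed statement of the main result}

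In this section we set up notation for quotients and state the theorem in full. We identify a graph $\Gamma$ with its vertex set, write $d$ or $d_\Gamma$ for its metric, and write $B(x,r)$ for the closed ball of radius $r$ about $x$. For a symmetric generating set $S$ of a group $G$, the Cayley graph $\Cay(G,S)$ is the graph on $G$ whose metric is the word metric $d_S(g,h)=\min\{k:g^{-1}h\in S^k\}$.

Let $H\lhd G<\Aut(\Gamma)$. The vertices of the \emph{quotient graph} $\Gamma/H$ are the orbits $H(x)$, also called \emph{fibres}, and two distinct fibres are adjacent when some edge of $\Gamma$ joins them. Since $gH(x)=H(g(x))$, the group $G$ acts on $\Gamma/H$ by automorphisms. Its image in $\Aut(\Gamma/H)$ is denoted by $G_{\Gamma/H}$.

\begin{theorem}[main result, detailed form; Tessera--Tointon {\cite[Theorem 2.3]{tt}}]\label{thm:main}
Each $K\ge1$ has an associated $n_0=n_0(K)$ with the following property. Suppose that $\Gamma$ is a connected, locally finite vertex-transitive graph satisfying
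\begin{equation}\label{eq:tripling}
\beta_\Gamma(3n)\le K\beta_\Gamma(n)
\end{equation}
for some integer $n\ge n_0$. Fix a vertex $e$ and a transitive subgroup $G<\Aut(\Gamma)$. Then $G$ has a normal subgroup $H$ for which
\begin{enumerate}[label=(\roman*)]
\item the fibres of $\Gamma\to\Gamma/H$ have diameter $O_K(n)$;
\item $G_{\Gamma/H}=G/H$;
\item $G_{\Gamma/H}$ contains a nilpotent normal subgroup whose rank, step and index are $O_K(1)$;
\item $S=\{g\in G_{\Gamma/H}:d_{\Gamma/H}(g(H(e)),H(e))\le1\}$ is finite and symmetric, and generates $G_{\Gamma/H}$;
\item the stabiliser in $G_{\Gamma/H}$ of each vertex of $\Gamma/H$ has order $O_K(1)$; and
\item $\Gamma$ admits a $(1,O_K(n))$-quasi-isometry to $\Cay(G_{\Gamma/H},S)$.
\end{enumerate}
Moreover, $n_0$ and the implied constants are effective.
\end{theorem}

Theorem \ref{thm:simple} follows from (iii), (iv) and (vi). From now on we fix $K$, $\Gamma$, $e$, $G$ and a positive integer $n$ satisfying \eqref{eq:tripling}. We do not need $n$ to be large until Proposition \ref{prop:nilp}. We abbreviate $\beta=\beta_\Gamma$ and $B_r=B(e,r)$, write $G_e$ for the stabiliser of $e$, and set
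\[
|g|=d(g(e),e)\qquad(g\in G).
\]
Thus $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$.

\section{Balls and quotients in vertex-transitive graphs}

In this section we collect three standard facts. The first comes from Ruzsa's triangle inequality, and versions of the other two appear in \cite{woess,tt}.

\begin{lemma}\label{lem:growth}
For every $k\in\N$ we have $\beta(kn)\le K^{k-1}\beta(n)$.
\end{lemma}
\begin{proof}
Let $r\ge n$. There are exactly $\beta(r)\beta(3n)$ pairs $(x,y)$ with $x\in B_r$ and $d(x,y)\le3n$. Each $y\in B_{r+n}$ is within $2n$ of some $w\in B_{r-n}$, and then forms such a pair with every $x\in B(w,n)$. Hence $\beta(r+n)\beta(n)\le\beta(r)\beta(3n)$, and so $\beta(r+n)\le K\beta(r)$.
\end{proof}

\begin{lemma}\label{lem:words}
The set $S_0=\{g\in G:|g|\le1\}$ is symmetric, and $S_0^k=\{g\in G:|g|\le k\}$ for every $k\ge1$. In particular, $S_0$ generates $G$.
\end{lemma}
\begin{proof}
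If $|g|\ge2$ then by transitivity there is $h\in G$ with $|h|=|g|-1$ and $h(e)$ adjacent to $g(e)$, so that $h^{-1}g\in S_0$. The lemma follows by induction.
\end{proof}

\begin{lemma}\label{lem:quotient}
Suppose that $H_1\lhd G$, that $|h|\le\Delta$ for all $h\in H_1$, and that $[G_e:G_e\cap H_1]\le q<\infty$. Let $H$ be the kernel of the action of $G$ on $\Gamma/H_1$. Then $H$ contains $H_1$ and satisfies conclusions (ii) and (iv) of Theorem \ref{thm:main}. It also satisfies (i), (v) and (vi), with the bounds $\Delta$, $q$ and $\Delta+1$, respectively.
\end{lemma}
\begin{proof}
The group $H$ contains $H_1$ and preserves each orbit of $H_1$, so the two groups have the same orbits. This gives (ii). For $x=g(e)$ and $h\in H_1$ we have $d(h(x),x)=|g^{-1}hg|\le\Delta$, which gives (i). The stabiliser of $H(e)$ in $G/H$ is $G_eH/H$, and the other stabilisers are conjugate to it, which gives (v). The fibres are finite, so $\Gamma/H$ is locally finite and $S$ is a finite union of cosets of $G_eH/H$. Lemma \ref{lem:words}, applied to $\Gamma/H$, then gives (iv).

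If two fibres are adjacent then every vertex of one has a neighbour in the other. A path in $\Gamma/H$ therefore lifts to $\Gamma$ from any starting point in its first fibre, and so
\[
d_{\Gamma/H}(H(x),H(y))\le d_\Gamma(x,y)\le d_{\Gamma/H}(H(x),H(y))+\Delta.
\]
For each $x\in\Gamma$ choose $g_x\in G/H$ taking $H(e)$ to $H(x)$. By Lemma \ref{lem:words}, the distance $d_S(g_x,g_y)$ equals $d_{\Gamma/H}(H(x),H(y))$ if $H(x)\ne H(y)$, and is at most $1$ otherwise. Moreover, each $g\in G/H$ is within distance $1$ of $g_x$ for any $x\in g(H(e))$. Thus $x\mapsto g_x$ is a $(1,\Delta+1)$-quasi-isometry.
\end{proof}

\section{An extremal function for the averaging operator}

In this section we construct the function $v$. Give each vertex mass $1/\beta(n)$, so that balls of radius $n$ have measure $1$, and write $\int$ for integration against this measure. We work in the corresponding real Hilbert space $\ell^2(\Gamma)$, writing $\|\cdot\|$ both for its norm and for the operator norm. The group $G$ acts on it orthogonally by $(gf)(x)=f(g^{-1}(x))$. Define
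\[
Tf(x)=\int_{B(x,n)}f.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
Tf(x)^2\le\int_{B(x,n)}f^2\le\|f\|^2,
\end{equation}
and integrating the first inequality over $x$ gives $\|T\|\le1$. The operator $T$ is self-adjoint and commutes with $G$. Set
\[
\Phi(f)=\int(Tf)^4,\qquad\Lambda=\sup_{\|f\|=1}\Phi(f).
\]
We have $\Phi(f)\le\|f\|^2\sup_xTf(x)^2\le\|f\|^4$, so the seminorm $\Phi^{1/4}$ is continuous and $\Lambda\le1$. If $f$ is the unit vector $1_{B_n}$ then $Tf$ has integral $1$ and is supported on $B_{2n}$, which has measure at most $K$. H\"older's inequality then gives $\Phi(f)\ge K^{-3}$. Thus
\[
K^{-3}\le\Lambda\le1.
\]

The next lemma is a simple instance of concentration-compactness \cite{lions}.

\begin{lemma}\label{lem:v}
There is a unit vector $v\in\ell^2(\Gamma)$ satisfying
\begin{equation}\label{eq:EL}
T\big((Tv)^3\big)=\Lambda v,
\end{equation}
such that for every $\eta>0$ there is an integer $R\ll_{K,\eta}n$ with $\int_{\Gamma\setminus B_R}v^2\le\eta$.
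\end{lemma}
\begin{proof}
Take unit vectors $f_k$ with $\Phi(f_k)\to\Lambda$. After translating them by elements of $G$, we may assume that each $|Tf_k|$ attains its maximum at $e$. After passing to a subsequence, we may assume that $f_k$ converges pointwise to some function $v$. Put $\tau(r)=1-\int_{B_r}v^2\in[0,1]$. Since balls are finite, $\int_{\Gamma\setminus B_r}f_k^2\to\tau(r)$ for each $r$. By \eqref{eq:CS} we have $\Phi(f_k)\le Tf_k(e)^2\le\int_{B_n}f_k^2$, so $\tau(n)\le1-\Lambda$.

The values of $Tf_k$ on $B_{r+n}$ depend only on the values of $f_k$ on $B_{r+2n}$, and its values off $B_{r+n}$ depend only on those of $f_k$ off $B_r$. Hence
\[
\Phi(f_k)\le\Phi(f_k1_{B_{r+2n}})+\Phi(f_k1_{\Gamma\setminus B_r})\le\Lambda\|f_k1_{B_{r+2n}}\|^4+\Lambda\|f_k1_{\Gamma\setminus B_r}\|^4.
\]
Letting $k\to\infty$ gives $1\le(1-\tau(r+2n))^2+\tau(r)^2$, which implies that $\tau(r+2n)\le\tau(r)^2$. It follows that
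\[
\tau((2j+1)n)\le(1-K^{-3})^{2^j}\qquad(j\ge0).
\]
This shows that $\|v\|=1$, and gives the required $R$.

A pointwise limit of unit vectors that is itself a unit vector is also their limit in norm, so $\Phi(v)=\Lambda$. For each $f\in\ell^2(\Gamma)$ the polynomial $t\mapsto\Lambda\|v+tf\|^4-\Phi(v+tf)$ is therefore non-negative and vanishes at $0$. Differentiating there gives $\Lambda\langle v,f\rangle=\int(Tv)^3\,Tf$, which is \eqref{eq:EL}.
\end{proof}

\section{Linearising the automorphism group}

In this section we use $v$ to construct the projection $P$. Given a bounded function $\psi$ on $\Gamma$, define the operator $M_\psi$ by $M_\psi f=T(\psi\,Tf)$. Then
\[
\langle M_\psi f,f\rangle=\int\psi\,(Tf)^2,\qquad\|M_\psi\|\le\sup|\psi|,\qquad gM_\psi g^{-1}=M_{g\psi}\quad(g\in G).
\]
Note that $M_\psi$ is the integral, with weight $\psi(x)$, of the rank-one projections onto the unit vectors $1_{B(x,n)}$. If $\psi$ is non-negative and integrable then $M_\psi$ is therefore a positive operator of trace $\int\psi$. In particular it is compact, and has at most $\lambda^{-1}\int\psi$ eigenvalues above any $\lambda>0$, counted with multiplicity.

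We also need the usual volume bound: in a normed space of dimension $k$, a subset of the closed unit ball whose points are at mutual distance at least $\varepsilon$ has at most $(1+2/\varepsilon)^k$ elements. Indeed, the open balls of radius $\varepsilon/2$ about these points are disjoint and lie in a ball of radius $1+\varepsilon/2$.

Given an orthogonal projection $P$ on $\ell^2(\Gamma)$, define
\[
\nu(g)=\|(g-1)P\|,\qquad Z(g)=P(g-1)P,\qquad z(g)=\|Z(g)\|\qquad(g\in G).
\]
Since $G$ acts orthogonally, $\nu(g^{-1}h)=\|gP-hP\|$. It follows that $\nu(gh)\le\nu(g)+\nu(h)$ and $\nu(g^{-1})=\nu(g)$. We also have $z(g)\le\nu(g)$, and $z(g^{-1})=z(g)$ because $Z(g^{-1})=Z(g)^*$.

\begin{prop}\label{prop:P}
There is an orthogonal projection $P$ of rank $D\le8K^3$ such that
\begin{enumerate}[label=(\roman*)]
\item $\nu(g)\le Cz(g)$ for every $g\in G$, where $C=500K^8$;
\item if $\nu(g)\le\frac12$ then $|g|\ll_Kn$; and
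\item for each $\delta>0$ there exists $m\ll_{K,\delta}1$ such that any set of more than $m$ elements of $S_0^n$ contains distinct $g,h$ with $\nu(g^{-1}h)\le\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v$ be given by Lemma \ref{lem:v}, and set $\psi=(Tv)^2$ and $M=M_\psi$. Then $0\le\psi\le1$ and $\int\psi\le1$, and \eqref{eq:EL} says that $Mv=\Lambda v$. At most $8/\Lambda$ eigenvalues of $M$ exceed $\Lambda/8$, so the eigenvalues cut $[\Lambda/8,\Lambda/4]$ into at most $9/\Lambda$ intervals. Writing $\gamma=\Lambda^2/72$, we can therefore find $\alpha\in[\Lambda/8,\Lambda/4]$ such that $M$ has no eigenvalue in $(\alpha,\alpha+\gamma)$. Let $P$ be the projection onto the sum of the eigenspaces with eigenvalue greater than $\alpha$. Its rank is at most $8K^3$, and $Pv=v$.

\medskip\noindent\emph{Proof of (i).} Let $g\in G$, and put $u=gv-v$. We first bound $\|u\|$ in terms of $z(g)$. Write $a=Tgv$ and $b=Tv$, so that $Tu=a-b$. Both $v$ and $gv$ satisfy \eqref{eq:EL}, so $\Lambda u=T(a^3-b^3)$. Taking the inner product with $u$ gives
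\[
\Lambda\|u\|^2=\int(a^2+ab+b^2)(Tu)^2\le\frac32\int(a^2+b^2)(Tu)^2=\frac32\Big(\langle Mg^{-1}u,g^{-1}u\rangle+\langle Mu,u\rangle\Big).
\]
Every $f$ satisfies $\langle Mf,f\rangle\le\|Pf\|^2+\alpha\|f\|^2$, and the vectors $Pu=Z(g)v$ and $Pg^{-1}u=-Z(g^{-1})v$ have norm at most $z(g)$. Thus $\Lambda\|u\|^2\le3z(g)^2+\frac34\Lambda\|u\|^2$, which is to say
\begin{equation}\label{eq:u}
\|u\|\le(12/\Lambda)^{1/2}z(g).
\end{equation}

We now bound $X=(1-P)gP$ in terms of $\|u\|$, by the argument of Davis and Kahan \cite{dk}. By \eqref{eq:CS} we have $|a|,|b|\le1$ and $|a-b|\le\|u\|$ everywhere, so
\[
\|gM-Mg\|=\|M_{a^2-b^2}\|\le2\|u\|.
\]
Since $P$ commutes with $M$, we have $XM-MX=(1-P)(gM-Mg)P$. On the range of $P$ the operator $M$ has an inverse of norm at most $(\alpha+\gamma)^{-1}$, whilst on the range of $1-P$ it has norm at most $\alpha$. Hence
\[
(\alpha+\gamma)\|X\|\le\|XM\|\le\|MX\|+2\|u\|\le\alpha\|X\|+2\|u\|,
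\]
and so $\|X\|\le2\|u\|/\gamma$. Since $(g-1)P=Z(g)+X$, this combines with \eqref{eq:u} to give
\[
\nu(g)\le\big(1+144\sqrt{12}\,\Lambda^{-5/2}\big)z(g)\le Cz(g).
\]

\medskip\noindent\emph{Proof of (ii).} Take $R\ll_Kn$ such that $\|v1_{\Gamma\setminus B_R}\|\le\frac13$. If $|g|>2R$ then $B_R$ and $g(B_R)$ are disjoint, so $\langle gv,v\rangle\le\frac23$. It follows that $\nu(g)\ge\|gv-v\|>\frac12$.

\medskip\noindent\emph{Proof of (iii).} Set $\eta=\delta^2/(144K^3)$, take the corresponding $R$ from Lemma \ref{lem:v}, and let $Y=B_{R+2n}$. By \eqref{eq:CS} we have $\psi\le\eta$ outside $B_{R+n}$, so $g\psi\le1_Y+\eta$ for every $g\in S_0^n$. For such $g$ we deduce the operator inequalities
\[
\alpha\,gPg^{-1}\le gMg^{-1}\le M_{1_Y}+\eta.
\]
Let $P'$ be the projection onto the sum of the eigenspaces of $M_{1_Y}$ with eigenvalue greater than $\eta$. Its rank $D'$ is at most $\beta(R+2n)/(\eta\beta(n))$, which is $O_{K,\delta}(1)$ by Lemma \ref{lem:growth}. Moreover,
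\[
\|(1-P')gP\|^2=\|(1-P')gPg^{-1}(1-P')\|\le2\eta/\alpha\le\delta^2/9.
\]
The operators $P'gP$ lie in the unit ball of a space of dimension $DD'$. Among any more than $m=(1+6/\delta)^{DD'}$ elements of $S_0^n$ there are therefore two, $g$ and $h$, with $\|P'gP-P'hP\|\le\delta/3$. These satisfy $\nu(g^{-1}h)=\|gP-hP\|\le\delta$.
\end{proof}

\section{Nilpotent subgroups}

In this section we show that the elements with $z(g)$ small generate a subgroup of bounded index that is essentially nilpotent. Fix $P$, $D$ and $C$ as in Proposition \ref{prop:P}, and put
\[
\delta=\frac1{100C^2},\qquad\Omega=\{g\in G:z(g)\le\delta\},\qquad F=\{g\in G:z(g)=0\},\qquad L=\langle\Omega\rangle.
\]
The set $\Omega$ is symmetric, and Proposition \ref{prop:P} (i) and (ii) imply that
\begin{equation}\label{eq:Omega}
|g|\ll_Kn\qquad(g\in\Omega).
\end{equation}
Part (i) also shows that $F=\{g\in G:gP=P\}$, so $F$ is a subgroup and $Z$ is constant on each coset $gF$.

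We have $Z(gh)-Z(g)-Z(h)=P(g-1)(h-1)P$ and $\|P(g-1)\|=\nu(g^{-1})=\nu(g)$, so
\begin{equation}\label{eq:add}
\|Z(gh)-Z(g)-Z(h)\|\le\nu(g)\nu(h).
\end{equation}
By induction on $k$, this implies that
\begin{equation}\label{eq:add.k}
\Big\|Z(g_1\cdots g_k)-\sum_iZ(g_i)\Big\|\le\sum_{i<j}\nu(g_i)\nu(g_j)\le\frac12\Big(\sum_i\nu(g_i)\Big)^2.
\end{equation}

\begin{lemma}\label{lem:comm}
If $g,h\in\Omega$ then $z([g,h])\le\frac12z(g)$.
\end{lemma}
\begin{proof}
Let $c=[g,h]$, so that $gh=(hg)c$. Applying \eqref{eq:add} to the pairs $(g,h)$, $(h,g)$ and $(hg,c)$ gives
\[
z(c)\le2\nu(g)\nu(h)+\nu(hg)\nu(c)\le2C^2\delta\,z(g)+2C^2\delta\,z(c),
\]
and $2C^2\delta=\frac1{50}$.
\end{proof}

\begin{lemma}\label{lem:discrete}
The function $z$ takes only finitely many values on $\Omega$.
\end{lemma}
\begin{proof}
Since $P$ has finite rank, there is a ball $Y$ about $e$ such that $\|1_{\Gamma\setminus Y}P\|\le\delta/2$. Let $V<G$ be the pointwise stabiliser of $Y$. Every $g\in V$ fixes the functions supported on $Y$, so satisfies $z(g)\le\nu(g)\le\delta$. It then follows from \eqref{eq:add} that
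\[
z(g^2)\ge2z(g)-C^2z(g)^2\ge\tfrac32z(g)\qquad(g\in V).
\]
As $z$ is bounded on the subgroup $V$, it must vanish there. Thus $V<F$, and $z(g)$ depends only on the restriction of $g$ to $Y$. By \eqref{eq:Omega} and local finiteness, the elements of $\Omega$ have only finitely many such restrictions.
\end{proof}

\begin{prop}\label{prop:nilp}
There exist $r\le6^{D^2}$ and $u_1,\ldots,u_r\in\Omega$ such that the groups $L_i=\langle F,u_1,\ldots,u_i\rangle$, for $0\le i\le r$, are normal in $L$, such that each $L_i/L_{i-1}$ is central in $L/L_{i-1}$, and such that $L_r=L$. If $n$ is large enough in terms of $K$ then, in addition, $G=S_0^nL$ and $[G:L]\ll_K1$.
\end{prop}
\begin{proof}
Start from $L_0=F$. For as long as $\Omega\not\subset L_{i-1}$, use Lemma \ref{lem:discrete} to choose $u_i\in\Omega\setminus L_{i-1}$ with $t_i=z(u_i)$ as small as possible. Then $0<t_1\le t_2\le\cdots\le\delta$, and
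\begin{equation}\label{eq:greedy}
z(g)<t_i\quad\Longrightarrow\quad g\in L_{i-1}.
\end{equation}
Lemma \ref{lem:comm} shows that $[f,h]\in F$ for all $f\in F$ and $h\in\Omega$, so $F\lhd L$. Together with \eqref{eq:greedy}, it also shows that $[u_i,h]\in L_{i-1}$ for all $h\in\Omega$. By induction, $u_i$ is central in $L$ modulo $L_{i-1}$, and $L_i\lhd L$.

To bound the number of steps, we show that the directions $\theta_i=Z(u_i)/t_i$ are separated. Let $i<j$, and set $k=\lfloor t_j/t_i\rfloor$, so that $t_j/2\le kt_i\le t_j$. The element $w=u_i^{-k}u_j$ does not lie in $L_{j-1}$, so $z(w)\ge t_j$ by \eqref{eq:greedy}. On the other hand, $k\nu(u_i)\le Ct_j$ and $\nu(w)\le2Ct_j$, so applying \eqref{eq:add.k} to the product $u_j=u_i^kw$ gives
\[
\|t_j\theta_j-kt_i\theta_i-Z(w)\|\le\tfrac12(3Ct_j)^2\le\tfrac1{10}t_j.
\]
Consequently,
\[
t_j\le z(w)\le(t_j-kt_i)+kt_i\|\theta_j-\theta_i\|+\tfrac1{10}t_j\le\big(\tfrac35+\|\theta_j-\theta_i\|\big)t_j,
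\]
and so $\|\theta_j-\theta_i\|\ge\frac25$. The $\theta_i$ are unit vectors in a normed space of dimension $D^2$, so there are at most $6^{D^2}$ of them. The process therefore stops at some $r\le6^{D^2}$, and then $L_r=L$.

Finally, Proposition \ref{prop:P} (iii) implies that $S_0^n$ meets at most $m$ left cosets of $L$, where $m\ll_K1$. If $n\ge m$ then the inclusions $L\subset S_0L\subset\cdots\subset S_0^nL$ cannot all be strict. Some $S_0^kL$ with $k<n$ is then invariant under left multiplication by $S_0$, and so equals $G$.
\end{proof}

To bound the vertex stabilisers we need one more lemma, which takes the place of the appeal to \cite{tointon} in the original proof. Its proof is a standard commutator calculation; compare \cite[\S1.2]{segal}.

\begin{lemma}\label{lem:closure}
Let $Q=\langle x_1,\ldots,x_r\rangle$ be nilpotent of step at most $r$, and let $V<Q$. Then each element of the normal closure of $V$ in $Q$ is a product of $O_r(1)$ elements of $V\cup\{x_1^{\pm1},\ldots,x_r^{\pm1}\}$.
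\end{lemma}
\begin{proof}
Let $W_1$ be the normal closure of $V$, and let $W_{k+1}=[W_k,Q]$, so that $W_{r+1}$ is trivial. Define sets $Y_k\subset W_k$ by
\[
Y_1=V,\qquad Y_{k+1}=\{[y_1,x_1]\cdots[y_r,x_r]:y_1,\ldots,y_r\in Y_k\}.
\]
It suffices to show that $W_k=Y_kW_{k+1}$ for every $k$, since then $W_1=Y_1\cdots Y_r$. The case $k=1$ holds because $V$ is central, and hence normal, modulo $W_2$.

Assume the statement for $k$, and work modulo $W_{k+2}$, so that $W_{k+1}$ is central. Each map $y\mapsto[y,x_i]$ is then a homomorphism $W_k\to W_{k+1}$ that is trivial on $W_{k+1}$, so its image is $\{[y,x_i]:y\in Y_k\}$. The product $Y_{k+1}$ of these images is therefore a central subgroup. Modulo $Y_{k+1}$ the group $W_k$ commutes with every $x_i$, so $W_{k+1}=[W_k,Q]\subset Y_{k+1}$, as required.
\end{proof}

\section{Proof of the main result}

It remains to replace $F$ by a normal subgroup of $G$ that absorbs most of $G_e$.

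\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n_0$ large enough for Proposition \ref{prop:nilp} to apply in full, and write $m=[G:L]\ll_K1$. The group $L/F$ is generated by the images of $u_1,\ldots,u_r$ and is nilpotent of step at most $r$, where $r\ll_K1$. Let $W$ be the smallest normal subgroup of $L$ containing $F$ and $G_e\cap L$. By Lemma \ref{lem:closure}, applied to the image of $G_e\cap L$ in $L/F$, each $w\in W$ is a product of $O_K(1)$ elements of $G_e\cup\Omega$. Hence $|w|\ll_Kn$ by \eqref{eq:Omega}.

Let $N$ be the kernel of the action of $G$ on $G/L$, so that $N\lhd G$, $N<L$ and $[G:N]\le m!$. Choose left coset representatives $g_1,\ldots,g_m\in S_0^n$ for $L$. Since $W\cap N$ is normal in $L$, its conjugates in $G$ are the groups $g_i(W\cap N)g_i^{-1}$, each of which is normal in $N$. Their product
\[
H_1=\prod_{i=1}^mg_i(W\cap N)g_i^{-1}
\]
is therefore a normal subgroup of $G$, and every $h\in H_1$ satisfies $|h|\ll_Kn$. Moreover, $H_1$ contains $G_e\cap N$, so $[G_e:G_e\cap H_1]\le m!$. Lemma \ref{lem:quotient} now provides a normal subgroup $H$ containing $H_1$ and satisfying (i), (ii), (iv), (v) and (vi).

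The subgroup $NH/H$ is normal in $G/H$, and has index at most $m!$. Since $H$ contains $F\cap N$, it is a quotient of $N/(F\cap N)\cong NF/F<L/F$. By Proposition \ref{prop:nilp}, the group $L/F$ has a central series with $r$ cyclic factors, and this property passes to subgroups and quotients. Thus $NH/H$ is nilpotent of rank and step at most $r$, which proves (iii).
\end{proof}

\begin{remarks*}\mbox{}
\begin{enumerate}[label=(\arabic*)]
\item Compactness was used only to find $v$, and has no influence on the constants, all of which can be read off from the proofs. For example, if $K\ge2$ then the radius $R$ in the proof of Proposition \ref{prop:P} (iii) is $O(n\log K)$ for our value of $\delta$, so one may take $n_0=\exp(K^{O(\log K)})$.
\item A graph of polynomial growth satisfies \eqref{eq:tripling} for a fixed $K$ and arbitrarily large $n$, so the argument above also proves the theorems of Gromov and Trofimov.
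\item By later work of Tessera and Tointon \cite[Corollary 1.3]{tt.doubling}, the hypothesis \eqref{eq:tripling} can be relaxed to $\beta_\Gamma(2n)\le K\beta_\Gamma(n)$, at the cost of worse constants.
\end{enumerate}
\end{remarks*}

\begin{thebibliography}{99}
\bibitem{bgt}
E. Breuillard, B. Green and T. Tao. The structure of approximate groups, \textit{Publ. Math. IHES} \textbf{116} (2012), 115--221.
\bibitem{bk}
P. Buser and H. Karcher. \textit{Gromov's almost flat manifolds}, Ast\'erisque \textbf{81} (1981).
\bibitem{carolino}
P. K. Carolino. \textit{The structure of locally compact approximate groups}, PhD thesis, University of California, Los Angeles (2015).
\bibitem{dk}
C. Davis and W. M. Kahan. The rotation of eigenvectors by a perturbation. III, \textit{SIAM J. Numer. Anal.} \textbf{7} (1970), 1--46.
\bibitem{gleason}
A. M. Gleason. Groups without small subgroups, \textit{Ann. of Math. (2)} \textbf{56} (1952), 193--212.
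\bibitem{almost.flat}
M. Gromov. Almost flat manifolds, \textit{J. Differential Geom.} \textbf{13} (1978), 231--241.
\bibitem{gromov}
M. Gromov. Groups of polynomial growth and expanding maps, \textit{Publ. Math. IHES} \textbf{53} (1981), 53--73.
\bibitem{gupta}
A. Gupta. The quantitative structure of approximate groups, arXiv:2612.19666.
\bibitem{jt}
Y. Jing and C.-M. Tran. Convex models and quantitative structures of approximate groups, research announcement, arXiv:2612.50744.
\bibitem{lions}
P.-L. Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{1} (1984), 109--145.
\bibitem{segal}
D. Segal. \textit{Words: notes on verbal width in groups}, London Math. Soc. Lecture Note Ser. \textbf{361}, Cambridge University Press (2009).
\bibitem{tt}
R. Tessera and M. C. H. Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth, \textit{Combinatorica} \textbf{41}(2) (2021), 263--298.
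\bibitem{tt.doubling}
R. Tessera and M. C. H. Tointon. Small doubling implies small tripling for balls of large radius, \textit{Discrete Anal.} 2025:9.
\bibitem{tointon}
M. C. H. Tointon. Freiman's theorem in an arbitrary nilpotent group, \textit{Proc. London Math. Soc. (3)} \textbf{109} (2014), 318--352.
\bibitem{trof}
V. I. Trofimov. Graphs with polynomial growth, \textit{Math. USSR-Sb.} \textbf{51} (1985), 405--417.
\bibitem{woess}
W. Woess. Topological groups and infinite graphs, \textit{Discrete Math.} \textbf{95} (1991), 373--384.
\end{thebibliography}
\end{document}
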